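\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
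\newcommand{\cZ}{\mathcal Z}\newcommand{\fo}{\mathfrak o}
\newcommand{\p}{\partial}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Symplectic homology with prescribed Betti numbers]{Symplectic and Rabinowitz Floer homology with prescribed Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finitely many terms, all sequences of Betti numbers of rational $S^1$-equivariant symplectic homology of Weinstein domains. The only restriction comes from computability theory, and every admissible sequence is realized on the ball of one fixed dimension. This produces Rabinowitz Floer homologies with any computable growth in the degree, Weinstein balls with irrational mean Euler characteristic, and Weinstein balls whose positive equivariant symplectic homology is bounded but not periodic. The main step shows that the Hochschild complex of any dg algebra of finite type is, up to a shift and a fixed summand of dimension sixteen, the symplectic chain complex of a Weinstein ball.
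\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Symplectic homology $SH_*(V)$ and Rabinowitz Floer homology $RFH_*(\p V)$ count closed Reeb orbits on the boundary of a Liouville domain $V$. Cieliebak and Oancea~\cite{CO} proved that, over a field, $RFH_*(\p V)$ is a self-dual Tate vector space with a topological splitting
\begin{equation}\label{eq:split}
RFH_*(\p V)\cong \overline{SH}_*(V)\oplus\overline{SH}{}^{\,1-*}(V)
\end{equation}
into reduced symplectic homology, which is discrete, and its linearly compact dual.

Which graded spaces occur? The classical examples suggest strong restrictions. They are zero or infinite dimensional, as observed in~\cite[\S1]{CO}. When their Betti numbers are bounded they tend to be periodic, and Abreu and Macarini~\cite[\S9, Question~2]{AM} ask whether this always holds for the positive equivariant theory. Both patterns are plausible, since each Reeb orbit comes with all its iterates and their indices are very regular.

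We show that over $\Q$ neither pattern holds in general, and we solve the realization problem for the equivariant groups $SH^{S^1}_*(V)$ up to finitely many degrees. All Floer homologies have rational coefficients and are graded so that the unit has degree $n=\frac12\dim V$. A \emph{Weinstein ball} is a Weinstein domain diffeomorphic to a closed ball.

\smallskip
{\bf Betti numbers. }
Call a function $b:\Z\to\N\cup\{\infty\}$ \emph{admissible} if there is a decidable relation $\mathsf R$ such that, for $d\in\Z$ and $r\in\N=\{0,1,\dots\}$,
$$
r<b(d)\iff \exists p\in\N\ \ \forall q\in\N:\ \mathsf R(d,r,p,q).
$$
In other words, the region below the graph of $b$ is a $\Sigma_2$ set. Every computable function is admissible.

\begin{theorem}\label{thm:main1}
There is an integer $n_0$ such that the following conditions on a function $b:\Z\to\N\cup\{\infty\}$ are equivalent.

(a) Some Weinstein domain $V$ with trivialized canonical bundle has $\dim SH_d^{S^1}(V)=b(d)$ for all but finitely many $d$.

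(b) For every $n\ge n_0$, some Weinstein ball of dimension $2n$ has this property.

(c) The function $b$ is admissible.
\end{theorem}

The finite error in (b) does not depend on $b$. Let $\Lambda=H_*(S^1)$, and let $H_n$ be the graded vector space of dimensions $1,3,3,1$ in degrees $n-4,\dots,n-1$.

\begin{theorem}\label{thm:main2}
Let $n\ge n_0$, and let $W$ be a graded vector space of at most countable dimension such that $d\mapsto\dim W_d$ is admissible. Then there is a Weinstein ball $V$ of dimension $2n$ with
\begin{gather*}
SH_*^{S^1}(V)\cong W\oplus H_n,\qquad SH_*(V)\cong (W\oplus H_n)\otimes\Lambda,\\
SH_*^{+,S^1}(V)\cong W\oplus H_n\oplus SH_*^{+,S^1}(B^{2n}_{\rm std}).
\end{gather*}
Its Rabinowitz Floer homology is the Tate vector space $D\oplus D^*[1]$, where $D$ is the discrete space $(W\oplus H_n)\otimes\Lambda$.
\end{theorem}

The Betti numbers can therefore grow at any computable rate, or be supported on any decidable set of degrees, the empty set included (up to finitely many exceptions). Recall that the \emph{mean Euler characteristic} of $V$ is the limit of $\frac1N\sum_{|d|\le N}(-1)^d\dim SH_d^{+,S^1}(V)$ as $N\to\infty$, when it exists. Kwon and van Koert~\cite{KvK} realized every rational value on contact $5$-spheres.

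\begin{corollary}\label{cor:main}
Let $n\ge n_0$.

(a) Every computable real number is the mean Euler characteristic of a Weinstein ball of dimension $2n$.

(b) There is a Weinstein ball of dimension $2n$ for which $\dim SH_d^{+,S^1}$ is bounded, vanishes for $d<0$, and is not eventually periodic.
\end{corollary}

Part (b) answers the question of Abreu and Macarini in the negative.

\smallskip
{\bf Hochschild homology. }
These results rest on a more general statement. Write $SC(V)$ for the symplectic chain complex and $C(\cA)$ for the Hochschild complex of a dg category $\cA$. Both are \emph{mixed complexes}, i.e., homotopy modules over $\Lambda$.

\begin{theorem}\label{thm:main3}
Let $\cA$ be a dg category of finite type over $\Q$. For all sufficiently large $n$ there is a Weinstein ball $V$ of dimension $2n$ and a quasi-isomorphism of mixed complexes
$$
SC(V)\simeq C(\cA)[2]\oplus (H_n\otimes\Lambda).
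$$
\end{theorem}

No duality is assumed on $\cA$. For example, $\cA$ can be the chains on the based loop space of any finite complex.

\begin{remark}
The proofs use characteristic zero in an essential way, and we have not estimated $n_0$. For the nonequivariant groups, Theorem~\ref{thm:main2} is a realization result and not a classification. In our examples $SH^+_*(V)\neq0$, so they leave open the algebraic form of the Weinstein conjecture.
\end{remark}

{\bf Organization of the paper. }
Sections~\ref{sec:finite}--\ref{sec:grid} are algebraic. Section~\ref{sec:finite} fixes conventions and constructs two categories $\cQ$ and $\cP$. Section~\ref{sec:betti} realizes admissible functions in cyclic homology. The model for this is the work of Baumslag, Dyer and Miller~\cite{BDM} on homology of finitely presented groups. Algorithms were encoded in Weinstein manifolds, in order to prove undecidability results, by Seidel~\cite{Se} and McLean~\cite{Mc}. Section~\ref{sec:grid} gives a combinatorial refinement of the fact, which we know from Efimov~\cite{Ef}, that a finite cell category is a quotient of one with a full exceptional collection.

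Section~\ref{sec:geom} realizes Keller's Calabi--Yau completions~\cite{Ke2} as wrapped Fukaya categories. For quivers this goes back to Etg\"u--Lekili~\cite{EL}, Lekili--Ueda~\cite{LU} and Karabas--Lee~\cite{KL2}. The idea of changing Floer homology by carving out Lagrangian disks and reattaching flexible handles comes from Abouzaid--Seidel~\cite{AS} and Lazarev--Sylvan~\cite{LS}.

The main theorems are proved in Section~\ref{sec:proofs}. The Hochschild complex of the Calabi--Yau completion of $\cB$ consists of $C(\cB)$ and one further summand for each positive integer. The category $\cP$ serves to remove all of these summands except the first, which becomes $H_n\otimes\Lambda$.

\section{Categories of finite type}\label{sec:finite}

We work over $\Q$ with homological gradings, and $[1]$ raises degrees by one. All operations are derived. A \emph{category} is a small dg category up to Morita equivalence, so its objects are perfect modules (left modules in the case of an algebra). We write $\cA/M$ for the quotient of $\cA$ by the thick subcategory $\langle M\rangle$ generated by an object, or a set of objects, $M$. An object is \emph{exceptional} if its endomorphism complex is $\Q$.

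\subsection{Finiteness}
A dg category is \emph{finite cell} if it is obtained from finitely many objects by successively adjoining finitely many free morphisms with prescribed differentials. A category is of \emph{finite type} if it is a compact object in the Morita homotopy theory. Equivalently, it has a generator, and the endomorphism algebra of any generator is a homotopy retract of a finite cell algebra~\cite[\S2]{TV}. Smooth and proper categories are of finite type, and categories of finite type are smooth. Finite type is preserved by tensor products and finite colimits. In particular, it is preserved by quotients by one object, and by the crossed product $\cA\rtimes_\phi\Z$, which is the coequalizer of $\id$ and an autoequivalence $\phi$.

The next lemma is Mather's trick~\cite{Mather}.

\begin{lemma}\label{lem:mather}
If $\phi$ is an automorphism of a dg algebra $A$ of finite type, then $A\rtimes_\phi\Z$ is quasi-equivalent to a finite cell dg category.
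\end{lemma}

\begin{proof}
Work with dg categories up to quasi-equivalence, and let $T(f)$ be the homotopy coequalizer of $\id$ and $f$. For $f:A\to A'$ and $g:A'\to A$ we have $T(gf)\simeq T(fg)$, since both are the union of the mapping cylinders of $f$ and $g$. Choose $i:A\to A'$ and $r:A'\to A$ with $A'$ finite cell and $ri\simeq\id$. Then $T(\phi)\simeq T(i\phi r)$. The latter is finite cell because $A'$ has a cylinder obtained from $A'\sqcup A'$ by attaching finitely many cells~\cite{KL1}.
\end{proof}

To keep the dimension fixed we shall work in families. A \emph{pencil} is a family of objects $M_c=\cone(f-cg)$, $c\in\Q$, where $f,g:a\to b$ are fixed closed morphisms. Constant families, direct sums of pencils, and images of pencils under functors are pencils.

\begin{lemma}\label{lem:pencil}
Let $N$ be an object of $\cC$ and $M_c$ a pencil in $\cC/N$. Then there is a pencil $N_c$ in $\cC$ with $\cC/N_c\simeq(\cC/N)/M_c$.
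\end{lemma}

\begin{proof}
The Verdier quotient is dense in $\cC/N$, so it contains every object of the form $a\oplus a[1]$~\cite{Th}. After replacing $M_c$ by $M_c\oplus M_c[1]$, we may thus assume that $a$ and $b$ lift to $\cC$. Write $f$ and $g$ as fractions with a common denominator. The numerators define a pencil lifting $M_c$, and we add $N$ to it.
\end{proof}

\subsection{Hochschild homology}
We write $C(\cA,M)$ for Hochschild chains with coefficients in a bimodule, and $M^k$ for the $k$-th tensor power over $\cA$. We use the following standard facts; see~\cite{Ke1,Ke2}.

\smallskip
(H1) The functor $C$ satisfies the K\"unneth formula. It takes direct sums of functors to sums of maps, and $[1]$ to $-1$. For a full subcategory $\cE\subset\cA$ there are exact triangles of bimodules and of mixed complexes
$$
\cA\otimes_\cE\cA\to\cA\to\cA/\cE,\qquad C(\cE)\to C(\cA)\to C(\cA/\cE).
$$

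(H2) The complex $C(\cA\rtimes_\phi\Z)$ is the sum over $j\in\Z$ of the cones of $1-\phi_*$ on $C(\cA,\phi^j)$. For smooth $\cA$ the same holds for Hochschild cochains, with fibres in place of cones.

(H3) The tensor category $T_\cA M=\bigoplus_{k\ge0}M^k$ satisfies $C(T_\cA M)=\bigoplus_{k\ge0}C_k$ as a mixed complex, where $k$ counts the letters from $M$. Here $C_0=C(\cA)$, and $C_k$ is the cone of an endomorphism of $C(\cA,M^k)$ for $k\ge1$. Moreover $C_1\simeq C(\cA,M)\otimes\Lambda$ as a mixed complex.

(H4) For smooth $\cA$, let $\Theta_\cA=\Hom_{\cA^e}(\cA,\cA^e)$ be the inverse dualizing bimodule. Then $C(\cA,\Theta_\cA\otimes_\cA M)$ computes $HH^{-*}(\cA,M)$. We have $\Theta_{\cA\otimes\cA'}=\Theta_\cA\otimes\Theta_{\cA'}$, and $\Theta_\cB=\cB\otimes_\cA\Theta_\cA\otimes_\cA\cB$ for a quotient $\cB$ of $\cA$.

\smallskip
The cones in (H2) and (H3) come from the two-term resolution of the diagonal relative to $\cA$. The last assertion of (H3) holds because the cyclic bar construction with one letter from $M$ is the free cyclic module on the bar construction of $(\cA,M)$.

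\subsection{An acyclic category}
Let $\mathsf D=\Q\langle x,\p\rangle/(\p x-x\p-1)$ be the Weyl algebra. It has the finite cell model $\Q\langle x,\p,h\rangle$ with $dh=\p x-x\p-1$, because the leading word $\p x$ has no self-overlaps. This remains true if $x$ and $\p$ are given opposite nonzero degrees. Let $\tau$ be the translation $x\mapsto x+1$ and put $\delta_j=\mathsf D/\mathsf D(x-j)$. We define
$$
\cQ=\mathsf D\rtimes_{\tau[1]}\Z,
$$
and denote by $\delta\in\cQ$ the image of $\delta_0$.

\begin{lemma}\label{lem:Q}
The $\delta_j$, $j\in\Z$, are exceptional and mutually orthogonal. The category $\cQ$ is of finite type, $\delta$ is exceptional, $C(\cQ)\simeq0$, and $HH^*(\cQ)$ has dimensions $1,1$ in degrees $0,1$.
\end{lemma}

\begin{proof}
On $\delta_j\cong\Q[\p]$ the operator $x-i$ is bijective for $i\ne j$, and surjective with kernel $\Q$ for $i=j$. This proves the first claim, and also that $\End(\delta)=\bigoplus_j\Hom(\delta_0,\tau^j\delta_0[j])=\Q$.

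Hochschild chains and cochains of $\mathsf D$ are computed by the Koszul complex of $\operatorname{ad}x$ and $\operatorname{ad}\p$. The polynomial Poincar\'e lemma gives $C(\mathsf D)\simeq\Q[2]$ and $HH^*(\mathsf D)=\Q$, with trivial action of $\tau$. With coefficients in $\tau^j$, $j\neq0$, the locally nilpotent operator $\operatorname{ad}x$ is replaced by the bijection $\operatorname{ad}x\pm j$, so both complexes are acyclic. Now apply (H2). The functor $\tau[1]$ acts by $-1$ on $C(\mathsf D)$ and fixes $1\in HH^0(\mathsf D)$.
\end{proof}

\subsection{A solvable crossed product}
Let $\K=\Q(\sqrt5)$, with ring of integers $\fo$ and conjugation $a\mapsto\bar a$. Put $\lambda=(3+\sqrt5)/2$, so that $\bar\lambda=\lambda^{-1}$. On the smooth $\Q$-algebra $R=\K[x,y,z]$ consider the automorphisms
\begin{align*}
T_a&:(x,y,z)\mapsto(x+a,\,y,\,z),\qquad a\in\fo,\\
\alpha&:(x,y,z)\mapsto(\lambda x,\,y+1,\,z),\\
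\beta&:(x,y,z)\mapsto(x,\,-y,\,z+1),
\end{align*}
where $T_a$ and $\alpha$ are $\K$-linear and $\beta$ conjugates the coefficients. They satisfy
$$
\alpha^{-1}T_a\alpha=T_{\lambda a},\qquad \beta T_a\beta^{-1}=T_{\bar a},\qquad \beta\alpha\beta^{-1}=\alpha^{-1}.
$$
So they generate $\Gamma=\Gamma_0\rtimes_\beta\Z$, where $\Gamma_0=\fo\rtimes_\alpha\Z$. This is a Poincar\'e duality group of dimension $4$, and its orientation character is trivial on $\Gamma_0$. Looking at $z$, $y$, $x$ in this order shows that $\Gamma$ acts freely on the geometric points of $\operatorname{Spec}R$. We define
$$
\cP=R\rtimes\Gamma,\qquad E=R=\cP\otimes_{\Q\Gamma}\Q .
$$
The algebra $\cP$ is of finite type, since it arises from $\K\otimes\Q[x,y,z]$ by four crossed products with $\Z$. The module $E$ is perfect, since $\Gamma$ has a finite classifying space.

\begin{proposition}\label{prop:P}
(a) The object $E$ is exceptional, and $\Hom(E,\Theta_\cP^k\otimes_\cP E)\simeq0$ for $k\ge1$.

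(b) We have $C(\cP,\Theta_\cP^k)\simeq0$ for $k\ge2$, and $HH^*(\cP)$ has dimensions $1,2,1$ in degrees $0,1,2$.
\end{proposition}

\begin{proof}
Let $R(j)=R\cdot\p_x^{\otimes j}$. Its generator is fixed by $\fo$ and multiplied by $\lambda^{-j}$ under $\alpha$. We first show that
\begin{equation}\label{eq:sol}
H^*(\Gamma_0;R(j))=0\ \text{ for } j\ge1,\qquad H^*(\Gamma_0;R)=H^0(\Gamma_0;R)=\K[z].
\end{equation}
The operator $T_1-1$ on $\K[x]$ is surjective with kernel $\K$. Hence $H^*(\fo;\K[x])=H^*(\fo/\Z;\K)$ consists of a $\K$-line in each of the degrees $0$ and $1$, and $\Hom(\fo,\K)$ surjects onto the second line. The cocycle $a\mapsto a$ is the coboundary of $x$. So the second line is spanned by $a\mapsto\bar a$, on which $\alpha$ acts by $\lambda^{-1}$. Thus, for $i=0,1$, the element $\alpha$ acts on $H^i(\fo;R(j))\cong\K[y,z]$ as $\lambda^{-i-j}$ times the translation of $y$. It follows that $\alpha-1$ is bijective for $i+j>0$, and surjective with kernel $\K[z]$ for $i=j=0$. This proves~\eqref{eq:sol}. Similarly, the splitting $\K[z]=\Q[z]\oplus\sqrt5\,\Q[z]$ shows that
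\begin{equation}\label{eq:beta}
\pm\beta-1:\K[z]\to\K[z]\ \text{ is surjective with kernel of $\Q$-dimension one.}
\end{equation}

For any bimodule $M$ we have $HH^*(\cP,M)=H^*(\Gamma;\Hom_{R^e}(R,M))$. For $M=\cP^e$ the coefficients are $\cP\otimes_R\bigwedge^3\Der R\otimes_R\cP[-3]$, an induced $\Gamma$-module. Poincar\'e duality for $\Gamma$ then gives
$$
\Theta_\cP\simeq L\otimes_R\cP[-7]=\bigoplus_{g\in\Gamma}Lg\,[-7],
$$
where $L$ is $\bigwedge^3\Der R$ twisted by the orientation character. As a $\Gamma_0$-module, $L=R(1)$. Up to a shift, $\Hom(E,\Theta_\cP^k\otimes_\cP E)$ computes $H^*(\Gamma;L^{\otimes k})$. So (a) follows from~\eqref{eq:sol} and~\eqref{eq:beta}.

By (H4), $C(\cP,\Theta_\cP^k)$ computes $HH^*(\cP,\Theta_\cP^{k-1})$. For $g\ne1$ the graph of $g$ misses the diagonal, so $HH^*(R,L^{\otimes(k-1)}g)=0$. By the Hochschild--Kostant--Rosenberg theorem we are left with a spectral sequence starting from
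$$
H^*\bigl(\Gamma;\ \textstyle\bigwedge^*\Der R\otimes_R L^{\otimes(k-1)}\bigr).
$$
Over $\Gamma_0$ the coefficient module is $(R(k-1)\oplus R(k))\otimes\bigwedge^*(\p_y,\p_z)$, and $\p_y,\p_z$ are invariant. For $k\ge2$ everything vanishes by~\eqref{eq:sol}. For $k=1$, equations~\eqref{eq:sol} and~\eqref{eq:beta} leave only the four classes $1$, $\sqrt5\,\p_y$, $\p_z$, $\sqrt5\,\p_y\wedge\p_z$, all in $H^0(\Gamma;-)$.
\end{proof}

\section{Cyclic homology with prescribed Betti numbers}\label{sec:betti}

The goal of this section is the following result.

\begin{theorem}\label{thm:alg}
There is a category $\cK$ of finite type with a pencil $K_c$ such that, for every $W$ as in Theorem~\ref{thm:main2}, some $c\in\N$ satisfies $C(\cK/K_c)\simeq W\otimes\Lambda$ as mixed complexes.
\end{theorem}

We first realize $W$ as a morphism complex, and then convert morphism complexes into Hochschild complexes.

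\subsection{Morphism complexes}
We use Matiyasevich's single-fold representation theorem~\cite{Mat}: for every recursively enumerable $Z\subset\N^l$ there is a function $f$ on some $\N^{l+l'}$, given by an integer polynomial in the variables $a_i$ and $2^{a_i}$, whose zero set projects \emph{bijectively} onto $Z$.

\begin{proposition}\label{prop:hom}
There is a category $\cM$ of finite type with objects $s,e$ and a pencil $M_c$ such that, for every $W$ as in Theorem~\ref{thm:main2}, some $c\in\N$ satisfies $\Hom_{\cM/M_c}(s,e)\simeq W$.
\end{proposition}

\begin{proof}
By Kleene's enumeration theorem there is one decidable relation $\mathsf R(c,d,r,p,q)$ such that every $\Sigma_2$ subset of $\Z\times\N$ equals $\{(d,r)\mid\exists p\,\forall q\ \mathsf R(c,d,r,p,q)\}$ for some $c$. Let $Z_0\subset\N^5$ consist of the tuples $(c,a_1,a_2,r,p)$ with $a_1a_2=0$ such that
$$
\text{for every $p'<p$ there is a $q$ for which $\mathsf R(c,a_1-a_2,r,p',q)$ fails.}
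$$
Define $Z_1\subset Z_0$ in the same way with $p'\le p$. Both sets are recursively enumerable. A tuple with $a_1a_2=0$ lies in $Z_0\setminus Z_1$ exactly when $p$ is the least witness for $(c,a_1-a_2,r)$. Hence, for a suitable $c$, the number $\dim W_d$ counts the tuples in $Z_0\setminus Z_1$ with first entry $c$ and $a_1-a_2=d$.

Choose single-fold representations $f_0(a_0,\dots,a_l)$ of $Z_0$ and $f_1(a_0,\dots,a_4,a'_1,\dots,a'_{l'})$ of $Z_1$. Let $\cO$ be the space of polynomials in $y_0,\dots,y_l$, $y'_1,\dots,y'_{l'}$, $w,w'$, where $y_1$ has degree $1$, $y_2$ has degree $-1$, and the other variables have degree $0$. For each variable take its Weyl algebra, crossed with $\Z$ acting by the dilation by $2$, and let $A$ be the tensor product of these algebras. Then $A$ is of finite type and $\cO$ is a perfect $A$-module. Substituting Euler operators for the $a_i$ and dilations for the $2^{a_i}$, we view $f_0,f_1$ as elements of $A$. They multiply the monomial $y^ay'^{a'}$ by their values at $(a,a')$.

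Let $\cZ$ be the tensor product of $\Q[x]$ with the category $P_0\to P_1$. Put
\begin{gather*}
\cM=A\otimes\cZ,\qquad M_c=A\otimes\cone(x-c:P_1\to P_1),\\
s_0=A\otimes P_0,\qquad e=\cO\otimes\cone(P_0\to P_1).
\end{gather*}
Inverting $x-c$ on $P_1$ leaves $\End(P_0)=\Q[x]$ unchanged and turns $\Hom(P_0,P_1)$ into $\Q[x,(x-c)^{-1}]$. Therefore
$$
U:=\Hom_{\cM/M_c}(s_0,e)\simeq\cO\otimes I_c,\qquad I_c=\Q[x,(x-c)^{-1}]/\Q[x],
$$
as a module over $A[x]$. Consider the operators
$$
L_1=f_1+\p_{w'},\qquad L_0=f_0+\p_w,\qquad L=y_0\p_{y_0}-x .
$$
For a scalar $\mu\neq0$, the operator $\mu+\p_w$ on $\Q[w]$ is bijective. For $\mu=0$ it is surjective with kernel $\Q$. The operator $\mu+(c-x)$ on $I_c$ behaves in the same way.

Let $U_1$ be the fibre of $L_1$ on $U$. Its homology is the span of the $y^ay'^{a'}$ with $f_1=0$, tensored with $\Q[w]\otimes I_c$. Let $U_2\simeq\Q[y,w]\otimes I_c$ be the Koszul complex of the elements $y_i'-1$ and $w'$ on $U$. The composite $U_1\to U\to U_2$ is injective on homology, because the representation $f_1$ is single-fold. So its cone $U_3$ has homology
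$$
\operatorname{span}\{y^a\mid(a_0,\dots,a_4)\notin Z_1\}\otimes\Q[w]\otimes I_c .
$$
The operators $L_0$ and $L$ commute with each other and with $L_1$, $y_i'$, $w'$. Let $U_4$ be their iterated fibre on $U_3$. Its homology has as a basis the $y^a$ with $f_0(a)=0$, $(a_0,\dots,a_4)\notin Z_1$ and $a_0=c$. Thus $U_4\simeq W$ for the value of $c$ chosen above.

Finally, $U_4$ is a finite complex of copies of $U$ whose differential has entries in $A[x]$ independent of $c$. Hence $U_4=\Hom_{\cM/M_c}(s,e)$ for a fixed finite complex $s$ of copies of $s_0$.
\end{proof}

\subsection{Cones and telescopes}

\begin{lemma}\label{lem:cone}
Let $f:\cA\to\cB$ be a functor between categories of finite type. Define $\Cone(f)$ as the pushout of $f$ and $i=-\otimes\delta:\cA\to\cA\otimes\cQ$. Then $\Cone(f)$ is of finite type, and $C(\cA)\to C(\cB)\to C(\Cone(f))$ is an exact triangle.
\end{lemma}

\begin{proof}
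A module over the pushout is a pair of modules over $\cB$ and $\cA\otimes\cQ$ with identified restrictions to $\cA$. Since $i$ is fully faithful, the module induced from a $\cB$-module $X$ is $(X,i_!f^*X)$. So $\cB\to\Cone(f)$ is fully faithful, and it has the same quotient as $i$. By (H1), $C$ takes the square to a pushout. It remains to recall that $C(\cA\otimes\cQ)\simeq0$.
\end{proof}

\begin{lemma}\label{lem:R}
There are categories $\cS,\cR$ of finite type, a functor $\cS\to\cR$, and an autoequivalence $\rho$ of $\cR$ such that $C(\cS)\simeq\Q[2]$ and $HH_*(\cR)=\Q[\rho^{\pm1}]\otimes HH_*(\cS)$.
\end{lemma}

\begin{proof}
The objects $\delta\otimes\delta_j$ of $\cQ\otimes\mathsf D$ are exceptional and mutually orthogonal, and the translation $\tau$ of the second factor permutes them freely. Let $\cQ_0$ be the quotient by $\delta\otimes\delta_0$, and $\cQ_\infty$ the quotient by all of them. By the K\"unneth formula, $C(\cQ\otimes\mathsf D,\tau^j)\simeq0$ for all $j$. So (H1) gives
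$$
C(\cQ_0)\simeq\Q[1],\qquad C(\cQ_\infty)\simeq\Q[\tau^{\pm1}][1],\qquad C(\cQ_\infty,\tau^j)\simeq0\ \text{ for } j\ne0.
$$
Put $\cS=\cQ_0\otimes\cQ_0$, $\cR=(\cQ_\infty\otimes\cQ_\infty)\rtimes_{\tau\otimes\tau}\Z$ and $\rho=\tau\otimes1$. The formula for $HH_*(\cR)$ follows from (H2).

Translates of an object become isomorphic in a crossed product. Hence $\cR$ is the quotient of $(\cQ\otimes\mathsf D)^{\otimes2}\rtimes\Z$ by just two objects, the products of $\delta\otimes\delta_0$ with a generator of $\cQ\otimes\mathsf D$ in either order. So $\cR$ is of finite type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $\cT$ be obtained from the category $\cM$ of Proposition~\ref{prop:hom} by freely adjoining a closed morphism $t:e\to s$ of degree zero. It is of finite type, and (H3) gives
$$
C(\cT)=\bigoplus_{k\ge0}C_k,\qquad C_1\simeq\Hom_\cM(s,e)\otimes\Lambda .
$$
The automorphism $\Phi$ which fixes $\cM$ and sends $t$ to $2t$ acts on $C_k$ by $2^k$. Consider the endofunctor
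$$
f=\bigl((\Phi\oplus\id[1]\oplus\id[1])\otimes\rho\bigr)\oplus\id[1]
$$
of $\cT\otimes\cR$. It acts on the summand $H_*(C_k)\otimes\Q[\rho^{\pm1}][2]$ of Hochschild homology by
$$
(2^k-2)\rho-1 .
$$
For $k=1$ this map is bijective. For $k\neq1$ it is injective, and $H_*(C_k)[2]\otimes1$ is a complement to its image. By Lemma~\ref{lem:cone}, the functor
$$
g:\cT\otimes\cS\to\cT\otimes\cR\to\Cone(f)
$$
therefore maps $\bigoplus_{k\ne1}C_k[2]$ quasi-isomorphically to $C(\Cone(f))$. Hence $\cK=\Cone(g)$ satisfies
\begin{equation}\label{eq:K}
C(\cK)\simeq C_1[3]\simeq\Hom_\cM(s,e)[3]\otimes\Lambda .
\end{equation}

By construction, $\cK$ is a finite colimit of categories $\cT\otimes\cX$ with $\cX$ of finite type. Let $K_c$ be the sum of the images of the objects $M_c\otimes g_\cX$, where $g_\cX$ is a generator of $\cX$. This is a pencil. The functors in the diagram preserve the subcategories $\langle M_c\otimes g_\cX\rangle$, because $\Phi$ fixes $\cM$. Since colimits commute with quotients, $\cK/K_c$ is the result of the same construction applied to $\cM/M_c$. The theorem now follows from~\eqref{eq:K} for $\cM/M_c$ and Proposition~\ref{prop:hom} for $W[-3]$.
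\end{proof}

\section{Grid presentations}\label{sec:grid}

In this section we present categories in a form that can be read as a handle decomposition.

A \emph{grid} of dimension $N$ is a product $G$ of $N\ge2$ finite totally ordered sets, each with at least two elements. Let $\Q G$ be the linearization of this poset. A \emph{cube} in $G$ is a product of $N$ sets, each consisting of one element or of two consecutive elements. In particular, vertices and edges are cubes. We identify a cube with its total cone, an object of $\Q G$. A \emph{presentation} of a category $\cB$ is a grid $G$ with a set $S$ of cubes and an equivalence $\cB\simeq\Q G/S$. We put
$$
K(G,S)=K_0(\Q G)/\text{(classes of the cubes in $S$)}.
$$

Modules over $\Q G/S$ are the diagrams $X$ of complexes on $G$ which \emph{vanish on $S$}, meaning that their total cone over each cube of $S$ is acyclic. An object $M$ of $\Q G$ is a contravariant diagram with finite dimensional homology, and it is determined by the functor $X\mapsto X(M)=M\otimes_{\Q G}X$.

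Let $\square_g$ be the largest cube with top vertex $g$. By cofinality, $X(\square_g)$ is the cone of $\colim_{h<g}X(h)\to X(g)$. Induction over $g$ then shows, for any subposet $I\subset G$, that
\begin{equation}\label{eq:kan}
\text{$X$ is the left Kan extension of $X|_I$}\iff X(\square_g)\simeq0\ \text{ for all } g\notin I.
\end{equation}

\begin{lemma}\label{lem:vertex}
Let $(G,S)$ be a presentation of $\cB$ and $M$ an object of $\Q G$. There is a presentation $(G',S')$ of $\cB$ with $G\subset G'$ and $S\subset S'$ such that:

(a) every vertex of $G'$ is isomorphic in $\cB$ to an object of $\Q G$, and some vertex $v$ is isomorphic to a shift of $M$;

(b) $K(G,S)\to K(G',S')$ is an isomorphism taking $[M]$ to $\pm[v]$;

(c) $\dim G'$ is bounded in terms of $G$ and the range of degrees in which $M$ has homology.

In particular, $(G',S'\cup\{v\})$ is a presentation of $\cB/M$.
\end{lemma}

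\begin{proof}
We may assume that $S$ is empty, since its cubes can be imposed afterwards.

\emph{Step 1: a topological model for $M$.} The object $M$ is a finite complex of representable modules, placed in a range of degrees $[d_0,d_1]$ whose length is bounded as in (c). Shift $M$ so that $d_1=2d_0-3$. We construct a finite pointed simplicial complex $Y$ of dimension at most $d_1$, with $(d_0-1)$-connected pointed subcomplexes $Y_g\subset Y_h$ for $h\le g$, such that $M$ is the diagram $g\mapsto\widetilde C_*(Y_g;\Q)$.

Add the representable modules one at a time, in order of degree. A copy of the module represented by $g$ in degree $d$ is attached along a class in $\widetilde H_{d-1}(Y_g;\Q)$. By the rational Hurewicz theorem, a nonzero multiple of this class is represented by a simplicial map from a sphere. Glue its simplicial mapping cone to all $Y_h$ with $h\le g$. Over $\Q$ the multiple does not affect the resulting module.

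After barycentric subdivision, the vertices of $Y$ have $d_1+1$ colours and each simplex has at most one vertex of each colour. Number the vertices $1,\dots,r$. To a simplex and a colour assign $(i,r+1-i)$ if the simplex has the vertex $i$ of that colour, and $(0,0)$ if it has none. This embeds the poset of simplices as a subposet of the grid $H=\{0,\dots,r\}^{2d_1+2}$.

Let $J\subset G\times H$ consist of the pairs $(g,\sigma)$ with $\sigma$ a simplex of $Y_g$, and let $J_0=G\times\{*\}$, where $*$ is the base vertex. The projection from $\{(h,\sigma)\in J\mid h\ge g\}$ to the poset of simplices of $Y_g$ is natural in $g$. It has the left adjoint $\sigma\mapsto(g,\sigma)$, so it is a homotopy equivalence. Consequently
\begin{equation}\label{eq:weight}
X(M)\simeq\cone\Bigl(\colim_{(g,*)\in J_0}X(g)\to\colim_{(g,\sigma)\in J}X(g)\Bigr).
\end{equation}

\emph{Step 2: the new grid.} Put $G'=G\times H\times\{0,1\}^2$ and write $\top$ for top elements. Let $I\subset G'$ be the union of
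$$
B=G\times H\times\{(1,0)\},\qquad J\times\{(0,0)\},\qquad z=(\top,*,0,1).
$$
Identify $G$ with $G\times\{0\}\times\{(1,0)\}$. Let $S'$ consist of
\begin{itemize}
\item the edges of $B$ in the directions of $H$;
\item the vertex $z$, and the edges $(g,\sigma,0,0)\to(g,\sigma,1,0)$ for $(g,\sigma)\in J$;
\item the cubes $\square_{g'}$ for $g'\notin I$.
\end{itemize}
Vanishing on these three families says, respectively, that $X|_B$ is pulled back from $G$, that $X|_I$ is the right Kan extension of $X|_B$, and that $X$ is the left Kan extension of $X|_I$. So $\Q G\to\Q G'/S'$ is an equivalence. The elements of $I$ below $v=(\top,\top,0,1)$ are $z$ and those of $J$, and the elements of $J$ below $z$ form $J_0$. Since $X(z)\simeq0$, the value $X(v)$ is the cone~\eqref{eq:weight}. This proves (a) and (c).

The relations in $S'$ express the class of each vertex of $G'$ inductively through vertices of $G$. So $K_0(\Q G)\to K(G',S')$ is onto. The map to $K_0(\Q G'/S')=K_0(\Q G)$ is a left inverse, and (b) follows.
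\end{proof}

\begin{lemma}\label{lem:cell}
Every finite cell dg category has a presentation whose vertices generate the same triangulated subcategory as its objects.
\end{lemma}

\begin{proof}
Suppose that $\cB$ has such a presentation, and let $a$ lie in this triangulated subcategory. Then $a$ lifts to the grid. By Lemma~\ref{lem:vertex} we may assume that a shift of $a$ is a vertex $v$ of the presentation $(G,S)$. Apply~\eqref{eq:kan} to
$$
(G\times\{0\})\cup\{(v,1)\}\subset G\times\{0,1\}
$$
and impose $S$ on $G\times\{0\}$. This presents a category with one new object $u$, whose modules are $\cB$-modules $X$ together with a complex $X(u)$ and an arbitrary map $X(a)\to X(u)$.

For $a=0$ this adjoins a disjoint object. To attach a cell $h$ with $dh=f$, where after a shift $f:b'\to b$ has degree zero, take $a=\cone(f)$. Then use Lemma~\ref{lem:vertex} to divide by the cone of $b\to a\to u$. A module over the result is a $\cB$-module $X$ with a retraction of $X(b)\to X(\cone f)$. Such a retraction is the same as a null-homotopy of $X(f)$, so we have presented $\cB\langle h\rangle$. Since $u$ has become isomorphic to $b$, the condition on vertices persists. The lemma follows by induction, starting from the zero category.
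\end{proof}

\begin{proposition}\label{prop:pres}
Let $\cA$ be of finite type and $M_c$ a pencil in $\cA\otimes\cP$. Then the categories $(\cA\otimes\cP)/M_c$ have presentations $(G_c,S_c)$ with $K(G_c,S_c)=0$ and with $\dim G_c$ bounded independently of $c$.
\end{proposition}

\begin{proof}
Let $g$ generate $\cA$, and represent $\cA$ by the endomorphism algebra $A$ of $g\oplus g[1]$. By Lemma~\ref{lem:mather},
$$
A\otimes\cP=\bigl(A\otimes(R\rtimes\Gamma_0)\bigr)\rtimes_\beta\Z
$$
has a finite cell model, and its objects have class zero in $K_0(\cA\otimes\cP)$. So Lemma~\ref{lem:cell} gives a presentation $(G,S)$ for which $K_0(\Q G)\to K_0(\cA\otimes\cP)$ vanishes. The $K_0$ of a dense triangulated subcategory injects~\cite{Th}. Hence $K_0(\Q G)$ is spanned by finitely many objects of $\langle S\rangle$. Dividing by them does not change the category, and by Lemma~\ref{lem:vertex}(b) it yields a presentation with $K(G,S)=0$.

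Lift the pencil to this grid by Lemma~\ref{lem:pencil}. The members of a pencil have homology in a common range of degrees, so one more application of Lemma~\ref{lem:vertex} finishes the proof.
\end{proof}

\section{Calabi--Yau completions are wrapped Fukaya categories}\label{sec:geom}

The $n$-Calabi--Yau completion of a smooth category $\cB$ is $\Pi_n(\cB)=T_\cB(\Theta_\cB[n-1])$. Tensor categories commute with extension of scalars, so (H4) gives Keller's formula
\begin{equation}\label{eq:keller}
\Pi_n(\cB)/S\simeq\Pi_n(\cB/S)
\end{equation}
for any set $S$ of objects of $\cB$. In this section we prove

\begin{theorem}\label{thm:geom}
Let $\cB$ have a presentation $(G,S)$ of dimension $N$ with $K(G,S)=0$. For every $n\ge N+3$ there is a Weinstein ball $V$ of dimension $2n$ with $\cW(V)\simeq\Pi_n(\cB)$.
\end{theorem}

\subsection{Weinstein pairs}
A \emph{Weinstein pair} $(X,F)$ is a Weinstein domain with a Weinstein hypersurface in its boundary. It has a partially wrapped Fukaya category and a functor $\cW(F)\to\cW(X,F)$. We call \emph{distinguished disks} the cocores of the critical handles of $X$ and the linking disks of the critical handles of $F$. They generate $\cW(X,F)$~\cite{CDGG,GPS}. We need the following known results.

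\smallskip
(W1) \emph{Gluing}~\cite[Theorem~1.28]{GPS}. If $(X,F)$ and $(X',F)$ are joined by the handle $F\times T^*[0,1]$, the wrapped category of the result is the pushout of $\cW(X,F)\leftarrow\cW(F)\to\cW(X',F)$.

(W2) \emph{Products}~\cite[\S3.2]{El},~\cite[Theorem~1.5 and \S\S7--9]{GPS}. The product of $(X,F)$ and $(X',F')$ is a Weinstein pair $(X\times X',F*F')$. Here $F*F'$ is glued from $F\times X'$ and $X\times F'$ along $F\times F'$, and its critical handles correspond to those of these three products. The distinguished disks of the product pair are the products of distinguished disks. The K\"unneth functor is thus an equivalence, and it is compatible with the functors from the hypersurfaces.

(W3) \emph{Removing handles}~\cite[Proposition~11.2]{GPS}. Removing critical handles from a Weinstein domain divides its wrapped category by their cocores. The cocore of a handle attached along a loose sphere is a zero object, being the image of its linking disk; see~\cite[Lemma~3.2]{Co}.

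(W4) \emph{Duality}~\cite[Corollary~1.4]{KuL}. Let $X=D^*Q$ with $Q$ closed and oriented of dimension $N$. Then $\cF=\cW(F)\to\cC=\cW(X,F)$ has a relative Calabi--Yau structure. In particular,
$$
\cone(\cC\otimes_\cF\cC\to\cC)\simeq\Theta_\cC[N].
$$

\smallskip
The last formula also holds when $X$ is Weinstein homotopic to the standard ball $B^{2N}$, $N\ge2$. Indeed, the boundary connected sum of $X$ with $D^*S^N$, taken away from $F$, is Weinstein homotopic to $D^*S^N$. By (W1) its partially wrapped category is the orthogonal sum of $\cW(X,F)$ and $\cW(D^*S^N)$, and $\cF$ maps to the first summand.

\subsection{Proof of Theorem~\ref{thm:geom}}
\emph{Step 1: the grid.} Consider a disk with $r+1$ boundary points as its hypersurface. Fix one of the complementary boundary intervals and join it to the others by disjoint arcs $P_1,\dots,P_r$. The partially wrapped category is the linearization of the ordered set $P_1\to\dots\to P_r$. Up to shift, the linking arcs are $P_1$, $P_r$ and the cones of $P_{i-1}\to P_i$. Give the disk the Weinstein structure with $r-1$ handles of index $0$ and with $1$-handles whose cocores are $P_2,\dots,P_{r-1}$. The distinguished disks are then the vertices and edges of the ordered set.

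Let $(X,F)$ be the product of such pairs, one for each factor of $G$. By (W2), $\cC:=\cW(X,F)\simeq\Q G$, and the distinguished disks are the cubes of $G$. Put $\cF=\cW(F)$.

\smallskip
\emph{Step 2: closing up.} Let $m=n-N\ge3$. The pair $(B^{2m+2},D^*S^m)$ given by the Legendrian unknot has category $\Q$, generated by the linking disk. Moreover $\cW(D^*S^m)=\Q\langle t\rangle$ with $|t|=m-1$, and $t$ maps to zero in $\Q$ for degree reasons. Let
$$
V_0=F*D^*S^m
$$
be the hypersurface of the product of this pair with $(X,F)$. It is a Weinstein domain of dimension $2n$. By (W1) and (W2), $\cW(V_0)$ is the pushout of
$$
\cC\otimes\Q\langle t\rangle\longleftarrow\cF\otimes\Q\langle t\rangle\longrightarrow\cF .
$$
The pushout is unchanged if we extend scalars along $\cF\to\cC$ in the middle and right terms. The diagram then becomes $T_\cC$ applied to the diagram of bimodules
$$
\cC[m-1]\longleftarrow\cC\otimes_\cF\cC[m-1]\longrightarrow0 .
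$$
The functor $T_\cC$ is a left adjoint, so (W4) gives $\cW(V_0)\simeq T_\cC(\Theta_\cC[N+m-1])=\Pi_n(\Q G)$.

The critical cocores of $V_0$ are the products of the distinguished disks of $(X,F)$ with a cotangent fibre of $S^m$. So they are the images of the cubes of $G$. Since $X$ and all its factors are contractible, $V_0$ is homotopy equivalent to the join of $S^m$ with the $N$ finite sets of boundary points. This is a wedge of $n$-spheres. For one disk, duality of arcs identifies $H^1(\text{disk},\text{points};\Z)$ with $K_0$. The K\"unneth formula for pairs therefore identifies $H^n(V_0;\Z)$ with $K_0(\Q G)$, and the class dual to a cocore with the class of its cube, up to sign.

\smallskip
\emph{Step 3: removing handles.} After a generic perturbation the critical handles of $V_0$ are attached last and disjointly. Let $V_1\subset V_0$ be obtained by removing those that correspond to $S$. By (W3) and~\eqref{eq:keller}, $\cW(V_1)\simeq\Pi_n(\cB)$. The domain $V_1$ is $(n-2)$-connected, and
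$$
H^n(V_1;\Z)=K(G,S)=0 .
$$
So its reduced integral homology is free and concentrated in degree $n-1$.

\smallskip
\emph{Step 4: making a ball.} The map $H_n(V_0,V_1;\Z)\to H_{n-1}(V_1;\Z)$ is a split surjection. After smooth handle slides, some of the removed handles therefore map to a basis of the target. Let $V$ be the union of $V_1$ with these handles. It is contractible with simply connected boundary, hence a ball by the $h$-cobordism theorem.

The cobordism from $\p V_1$ to $\p V$ has an almost complex structure inherited from $V_0$ and only handles of index $n>2$. By~\cite[Theorem~13.1]{CE} it carries a flexible Weinstein structure extending that of $V_1$. By (W3), $\cW(V)\simeq\cW(V_1)\simeq\Pi_n(\cB)$. The domains $V_0$, $V_1$, $V$ are $2$-connected, so their grading and orientation data are unique. \qed

\section{Symplectic homology of Weinstein balls}\label{sec:proofs}

In this section we prove the results of the Introduction. For a Weinstein domain $V$ with trivialized canonical bundle, the open-closed map is an isomorphism~\cite{Ga1,CDGG}, and it lifts to a map of mixed complexes~\cite{Ga2}. In our grading this reads
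\begin{equation}\label{eq:OC}
C(\cW(V))\simeq SC(V),\qquad HC_*(\cW(V))\cong SH_*^{S^1}(V).
\end{equation}

\subsection{Realizing Hochschild complexes}
Theorem~\ref{thm:main3} is the case $M_c=0$ of the following statement.

\begin{theorem}\label{thm:family}
Let $\cA$ be of finite type and $M_c$ a pencil in $\cA$. There is an $n_0$ such that, for all $n\ge n_0$ and $c\in\Q$, some Weinstein ball $V$ of dimension $2n$ satisfies
$$
SC(V)\simeq C(\cA/M_c)[2]\oplus(H_n\otimes\Lambda).
$$
\end{theorem}

\begin{proof}
Put $\Sigma=(\cQ\otimes\cP)/(\delta\otimes E)$ and $\Sigma'=\cQ/\delta$. Each is the quotient of a category with acyclic Hochschild complex by an exceptional object, so $C(\Sigma)\simeq C(\Sigma')\simeq\Q[1]$. By Proposition~\ref{prop:pres}, $\cA\otimes\cQ\otimes\cP$ has a presentation on some grid $G$. Let $\cC_0=\Q G\otimes\cQ$. By Lemma~\ref{lem:pencil} there is a pencil $N_c$ with
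$$
\cC_0/N_c\simeq(\cA/M_c)\otimes\Sigma\otimes\Sigma' .
$$
We define
$$
\cC=\cC_0\otimes\cP,\qquad \cE=\langle N_c\otimes E\rangle\subset\cC,\qquad \cB=\cC/\cE .
$$
Proposition~\ref{prop:pres} and Theorem~\ref{thm:geom} give an $n_0$, independent of $c$, such that $\Pi_n(\cB)$ is the wrapped category of a Weinstein ball $V$ of dimension $2n$ for all $n\ge n_0$. By~\eqref{eq:OC}, it remains to compute the summands $C_k$ of $C(\Pi_n(\cB))$ in (H3).

Since $E$ is exceptional, $\cE\simeq\langle N_c\rangle$. Both $C(\cC_0)$ and $C(\cC)$ are acyclic because of the factor $\cQ$. Applying (H1) twice gives
$$
C_0=C(\cB)\simeq C(\cE)[1]\simeq C(\cC_0/N_c)\simeq C(\cA/M_c)[2].
$$

Now let $k\ge1$. By (H4) and cyclic invariance of Hochschild chains,
$$
C(\cB,\Theta_\cB^k)\simeq C\bigl(\cC,(\Theta_\cC\otimes_\cC\cB)^k\bigr).
$$
Replace each of the $k$ copies of $\cB$ by the cone of $\cC\otimes_\cE\cC\to\cC$. The right hand side becomes the total cone of a cube with $2^k$ terms, one of which is $C(\cC,\Theta_\cC^k)$. Every other term has the form
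$$
C\bigl(\cE,\ \Theta_\cC^{j_1}|_\cE\otimes_\cE\dots\otimes_\cE\Theta_\cC^{j_r}|_\cE\bigr),\qquad j_1,\dots,j_r\ge1 .
$$
The value of the bimodule $\Theta_\cC^j|_\cE$ on the generator $N_c\otimes E$ has the tensor factor $\Hom(E,\Theta_\cP^j\otimes_\cP E)$, which vanishes by Proposition~\ref{prop:P}(a). Therefore
$$
C(\cB,\Theta_\cB^k)\simeq C(\cC,\Theta_\cC^k)\simeq C(\cC_0,\Theta_{\cC_0}^k)\otimes C(\cP,\Theta_\cP^k).
$$
For $k\ge2$ this is acyclic by Proposition~\ref{prop:P}(b), so $C_k\simeq0$. For $k=1$ it computes $HH^*(\Q G)\otimes HH^*(\cQ)\otimes HH^*(\cP)$. The first factor is $\Q$, as $G$ is a contractible poset. So the product has dimensions $1,3,3,1$ in homological degrees $0,-1,-2,-3$. After the shift by $n-1$ we obtain $C_1\simeq H_n\otimes\Lambda$.
\end{proof}

\subsection{Betti numbers}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $n_0$ be given by Theorem~\ref{thm:family} for the category $\cK$ and the pencil $K_c$ of Theorem~\ref{thm:alg}. It does not depend on $W$. Choosing $c$ for the space $W[-2]$, we obtain a ball $V$ with
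$$
SC(V)\simeq(W\oplus H_n)\otimes\Lambda
$$
as a mixed complex. This gives $SH_*(V)$ and $SH_*^{S^1}(V)$. It also shows that the periodicity operator $u$ of degree $-2$ vanishes on $SH_*^{S^1}(V)$.

Consider the $u$-linear exact triangle~\cite{BO}
$$
H_{*+n}(V,\p V)\otimes H_*(BS^1)\to SH_*^{S^1}(V)\to SH_*^{+,S^1}(V).
$$
The operator $u$ is surjective on the first term, so the first map is zero. Hence $SH_*^{+,S^1}(V)$ is the sum of $SH_*^{S^1}(V)$ and one copy of $\Q$ in each of the degrees $n+1,n+3,\dots$. These copies form $SH_*^{+,S^1}(B^{2n}_{\rm std})$.

Finally, the map $SH^{-*}(V)\to SH_*(V)$ factors through $H_{*+n}(V)\to H_{*+n}(V,\p V)$~\cite{CFO}, which vanishes for a ball. So the reduced groups in~\eqref{eq:split} equal the unreduced ones, and the description of $RFH_*(\p V)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Theorem~\ref{thm:main2} gives (c)$\Rightarrow$(b), and (b)$\Rightarrow$(a) is clear.

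Assume (a). Up to deformation, $V$ is the total space of a Lefschetz fibration with Weinstein fibre $F$~\cite{GP}. The thimbles form a full exceptional collection in the proper category $\cW(V,F)$, and $\cW(V)$ is its quotient by finitely many linking disks~\cite[Corollary~1.17 and Theorem~1.20]{GPS}. So $\cW(V)$ is of finite type. By Proposition~\ref{prop:pres}, $\cW(V)\otimes\Sigma$ has a presentation, where $\Sigma$ is as in the proof of Theorem~\ref{thm:family}. Its cyclic homology is $SH_*^{S^1}(V)[1]$.

The vertices and cubes of this presentation span a finite dimensional dg category over $\Q$. The quotient is modelled by freely adjoining a contraction of each cube in $S$. The cyclic complex of this model has a computable basis, grading and differential. Its $d$-th Betti number exceeds $r$ if and only if \emph{there exist} $r+1$ cycles of degree $d$ such that \emph{for every} chain and every nonzero tuple of rational coefficients, the boundary of the chain differs from the corresponding combination of the cycles. So the Betti numbers form an admissible function. Shifting the argument and changing finitely many values preserve admissibility, and (c) follows.
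\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) Given a computable real number $\chi$, put $\gamma=\chi-(-1)^{n+1}/2$ and choose a computable sequence of integers $m_j$ with $|m_j-2j\gamma|\le1$. Apply Theorem~\ref{thm:main2} to the space $W$ which vanishes in negative degrees and has
$$
\dim W_{2j}=\max(m_{j+1}-m_j,0),\qquad \dim W_{2j+1}=\max(m_j-m_{j+1},0),\qquad j\ge0.
$$
The summands $W$, $H_n$ and $SH_*^{+,S^1}(B^{2n}_{\rm std})$ contribute $\gamma$, $0$ and $(-1)^{n+1}/2$ to the mean Euler characteristic.

(b) Take $W_d=\Q$ if $d$ is a perfect square, and $W_d=0$ otherwise.
\end{proof}

\end{document}
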